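\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=3cm]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Hom}{Hom}

\title{Geodesic cycles on non-congruence hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

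\begin{document}

\begin{abstract}
We show that the theorem of Bergeron, Millson and Moeglin on the generation of homology by totally geodesic submanifolds is false without its congruence hypothesis. Every closed arithmetic hyperbolic $n$-manifold of simplest type has a finite cover on which generation fails in all degrees $2\le j\le n-1$. For $j\ge n/2$, the span of these submanifolds even has bounded dimension along a sequence of covers whose $j$-th Betti number grows linearly.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In 1976, Millson \cite{Mil76} exhibited closed hyperbolic manifolds of every dimension with positive first Betti number. His examples were arithmetic, and his homology classes were carried by totally geodesic hypersurfaces. Millson and Raghunathan \cite{MR81} extended the construction to all codimensions, and Kudla and Millson \cite{KM90} related the resulting cycles to theta series. This raised the question of how much of the homology such cycles account for.

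Let $M=\Gamma\backslash\Hy^n$, $n\ge3$, be a closed arithmetic hyperbolic manifold \emph{of simplest type}. This means that $\Gamma$ is commensurable with the unit group of a quadratic form over a totally real field. Write
\[
 Z_j(M)\subseteq H_j(M,\Q)
\]
for the span of the classes of all closed oriented immersed totally geodesic submanifolds of dimension $j$. Bergeron, Millson and Moeglin \cite[Thm.~1.5]{BMM17} proved the following analogue of the Hodge conjecture. If $\Gamma$ is a \emph{congruence} subgroup, then
\begin{equation}\label{eq:BMM}
 Z_j(M)=H_j(M,\Q)\qquad\text{for } j>2n/3 .
\end{equation}
In particular, totally geodesic hypersurfaces generate $H_{n-1}(M,\Q)$ once $n\ge4$.

Their proof rests on the theta correspondence and on Arthur's classification, and so does not apply to other subgroups of finite index. The statement itself is purely geometric, and every finite cover of $M$ contains a dense family of totally geodesic submanifolds of each dimension. Moreover, the companion results on the non-vanishing of these cycles hold without any congruence assumption \cite{BHW11}. Whether \eqref{eq:BMM} holds for all arithmetic manifolds of simplest type has, to our knowledge, remained open. Chen \cite[Sec.~5]{Che26}, who recently used the hypersurface case to prove a twisted Singer conjecture for congruence manifolds, remarks that the assumption might be unnecessary. We answer the question in the negative (cf.\ Theorems~\ref{thm:high} and~\ref{thm:low}).

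\begin{thm}\label{thm:main}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type and let $2\le j\le n-1$. There are a finite cover $M_1$ of $M$ and an epimorphism $\alpha\colon\pi_1(M_1)\to\Z$ such that, for all sufficiently large primes $\ell$, the cyclic cover $M_\ell\to M_1$ defined by $\alpha\bmod\ell$ satisfies
\begin{enumerate}[label=\alph*)]
\item $\dim\bigl(H_j(M_\ell,\Q)/Z_j(M_\ell)\bigr)\ge\ell-b_j(M_1)$,
\item $\dim Z_j(M_\ell)\le b_j(M_1)$, provided that $j\ge n/2$.
\end{enumerate}
\end{thm}

Thus, throughout the range $2n/3<j<n$ in which geodesic cycles generate everything on congruence manifolds, they may generate an arbitrarily small fraction on non-congruence ones. Generation also fails in all degrees $2\le j\le n-1$ on a single cover (cf.\ Corollary~\ref{cor:all}). This range is optimal, since closed geodesics always generate $H_1$. The negative results and conjectures of \cite{BMM17} concern special cycles of dimension at most $2n/3$ on congruence manifolds, and do not bear on the range of \eqref{eq:BMM}.

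The difficulty in Theorem~\ref{thm:main} is that infinitely many submanifolds must be controlled at once. This is done by a finiteness theorem for their first homology.

\subsection*{An integral Lefschetz theorem}

For congruence hyperbolic manifolds, Bergeron and Clozel \cite{BC13} showed that a complex cohomology class of small degree is detected by its restrictions to the Hecke translates of a totally geodesic submanifold. We need a statement about each individual submanifold, with integral coefficients and for arbitrary subgroups of finite index. In degree one the following holds (cf.\ Subsection~\ref{ssec:periods}).

\begin{thm}\label{thm:lefschetz}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of simplest type, $n\ge3$. As $N$ runs through the closed connected immersed totally geodesic submanifolds of dimension at least $2$, only finitely many subgroups of $H_1(M,\Z)$ occur as the image of $H_1(N,\Z)$. For all but finitely many hypersurfaces $N$, the index of this image is finite and bounded in terms of $M$.
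\end{thm}

The proof plays two properties of $N$ against each other. First, $N$ is commensurable, with bounded degree, to a manifold with a uniform spectral gap. Hence a definite proportion of any lift of $N$ to an abelian cover of $M$ lies in a region of bounded size. Second, a sequence of such submanifolds equidistributes. If the images in homology became arbitrarily sparse, the lifts would converge to a finite, absolutely continuous, flow-invariant measure on a hyperbolic manifold of infinite volume, which is impossible. The conflict between spectral gaps and long abelian covers is classical \cite{Ran74}. The device of lifting equidistributing measures to a bundle and passing to the limit is taken from Bader, Fisher, Miller and Stover \cite{BFMS21}.

For Theorem~\ref{thm:main} with $j>n/2$, we bend a geodesic cycle and find a class $\alpha$ which vanishes on the bent cycle and on a dual cycle, but on no totally geodesic $j$-manifold. The bent cycle then has $\ell$ independent lifts to $M_\ell$. On the other hand, Theorem~\ref{thm:lefschetz} forces every geodesic $j$-cycle of $M_\ell$ to be invariant under the deck group. For $j\le n/2$, a retraction onto a submanifold of dimension $2j$ replaces the bending.

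\section{Hyperbolic setting}

\subsection{Arithmetic manifolds of simplest type}

Let $F\subset\R$ be a totally real number field. An anisotropic quadratic space $V$ over $F$ of dimension $n+1\ge3$ is \emph{admissible} if $V_\R=V\otimes_F\R$ has signature $(n,1)$ and $V$ is definite at the other real places. The negative lines in $V_\R$ form the hyperbolic space $\Hy^n$, on which $G=\SO_0(V_\R)$ acts. A \emph{congruence subgroup} is the intersection of $G$ with a congruence subgroup of $\SO(V)(F)$.

\begin{de}
A closed hyperbolic manifold is \emph{arithmetic of simplest type} if it has the form $\Gamma\backslash\Hy^n$ with $\Gamma$ commensurable to a congruence subgroup attached to an admissible space.
\end{de}

From now on we fix $V$ with $n\ge3$ and a torsion-free congruence subgroup $\Gamma_0$. Unless stated otherwise, $\Gamma$ is an arbitrary subgroup of finite index in $\Gamma_0$ and $M=\Gamma\backslash\Hy^n$. Every manifold in the commensurability class has a finite cover of this form.

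\subsection{Geodesic cycles}

For a totally geodesic subspace $P\subseteq\Hy^n$, let $U_P\subseteq V_\R$ be its linear span, $\partial P$ its sphere at infinity, and $\Gamma_P$ its stabiliser. Let $\cP_m$ be the set of subspaces $P$ of dimension $m$ for which $\Gamma_P\backslash P$ is compact, and put $\cP=\bigcup_{m=2}^n\cP_m$. These sets do not depend on $\Gamma$. We call $P$ \emph{rational} if $U_P$ is defined over $F$. In that case the pointwise stabiliser of $U_P^\perp$ in $\Gamma$ already acts cocompactly on $P$.

If $P\in\cP_j$ and $\Gamma_P\backslash P$ is orientable, we write $[P]\in H_j(M,\Q)$ for its class, which is defined up to sign. These classes span $Z_j(M)$. Indeed, a totally geodesic immersion of a closed connected oriented manifold factors through some $\Gamma_P\backslash P$, and its rational class vanishes if that quotient is not orientable.

\begin{lemma}\label{lem:nested}
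If $P\subseteq Q$ both have cocompact stabilisers, then $\Gamma_P\cap\Gamma_Q$ has finite index in $\Gamma_P$.
\end{lemma}

\begin{proof}
The $\Gamma$-translates of $Q$ form a locally finite family. Hence only finitely many of them contain $P$, and $\Gamma_P$ permutes these.
\end{proof}

\subsection{The spectral gap}

We write $\lambda_1$ for the first positive eigenvalue of the Laplacian on functions.

\begin{thm}[{\cite{GJ78,Vig83} for $m=2$, \cite{BS91} for $m\ge3$}]\label{thm:gap}
Let $\Lambda$ be a congruence subgroup attached to any admissible space of dimension $m+1\ge3$ over any totally real field. Then $\lambda_1(\Lambda\backslash\Hy^m)\ge3/16$.
\end{thm}

Not every element of $\cP$ is rational. The others arise by restriction of scalars, as shown by Belolipetsky, Bogachev, Kolpakov and Slavich \cite{BBKS}. We include the part of the argument that we need.

\begin{prop}\label{prop:gap}
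For every $P\in\cP$ we have $\lambda_1\bigl((\Gamma_0)_P\backslash P\bigr)\ge3/16$.
\end{prop}

\begin{proof}
Put $\Lambda=(\Gamma_0)_P$ and $U=U_P\otimes\C$. By the Borel density theorem, $U$ is an irreducible $\Lambda$-module. It occurs with multiplicity one in $V\otimes_F\C$, because $\Lambda$ is unbounded on $U$ and bounded on $U^\perp$. Hence, for each automorphism $\sigma$ of $\C$, the conjugate $U^\sigma\subseteq V\otimes_{F,\sigma}\C$ is a non-degenerate irreducible submodule of multiplicity one.

If $\sigma$ fixes $F$, then $U^\sigma=U$ or $U^\sigma\subseteq U^\perp$. So the distinct conjugates of $U$ over $F$ are pairwise orthogonal and finite in number. The field of definition of $U$ is therefore a finite extension $E\subset\R$ of $F$. Let $U_E$ be the corresponding quadratic space over $E$.

Suppose that $\sigma$ is not the identity on $E$. Then $U^\sigma$ lies in the complexification of a definite real $\Lambda$-module, namely $U_P^\perp$ or $V\otimes_{F,\sigma}\R$. Being unitary and self-dual, it is isomorphic to its complex conjugate, and by multiplicity one the two subspaces are equal. Thus $\sigma(E)\subset\R$ and $U_E$ is definite at $\sigma$. The space $U_E$ is also anisotropic, since either $E\ne\Q$ or $U_E\subseteq V$. So it is admissible.

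The action on the orthogonal sum of the $F$-conjugates of $U$ defines an $F$-embedding $\operatorname{Res}_{E/F}\SO(U_E)\to\SO(V)$. The preimage of $\Gamma_0$ contains a congruence subgroup attached to $U_E$. Hence $\Lambda\backslash P$ has a finite cover to which Theorem~\ref{thm:gap} applies, and $\lambda_1$ does not increase under finite covers.
\end{proof}

\section{Equidistribution}

For $P\in\cP$, let $m_P$ be the Liouville measure on $T^1P\subseteq T^1\Hy^n$, normalised so that $\Gamma_P\backslash T^1P$ has mass one. The Radon measure
\begin{equation}\label{eq:nu}
 \nu_P=\sum_{\gamma\in\Gamma/\Gamma_P}\gamma_*m_P
\end{equation}
is the $\Gamma$-invariant lift of a probability measure on $T^1M$. Convergence of such measures is understood against compactly supported continuous functions. Fix a subspace $\Hy^m\subseteq\Hy^n$ with $m\ge2$, and let $G_m\cong\SO_0(m,1)$ be the corresponding subgroup of $G$.

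\begin{thm}[{Mozes--Shah \cite{MS95}, in the form of \cite[Thm.~3.3]{BFMS21}}]\label{thm:MS}
Let $\mu_i$ be homogeneous $G_m$-ergodic probability measures on $\Gamma\backslash G$ which converge to $\mu$. Then $\mu$ is homogeneous and $G_m$-ergodic, and for all large $i$ there is $h_i\in G$ with $\supp\mu_i\subseteq(\supp\mu)h_i$.
\end{thm}

\begin{cor}\label{cor:MS}
Let $(P_i)$ be a sequence in $\cP$. After passing to a subsequence and replacing each $P_i$ by a $\Gamma$-translate, there is $P\in\cP$ with $P_i\subseteq P$ for all $i$ and $\nu_{P_i}\to\nu_P$.
\end{cor}

\begin{proof}
We may assume that all $P_i$ have dimension $m$. Fix a unit vector tangent to $\Hy^m$ at a point $o$, and use it to project $G$ onto $T^1\Hy^n$. By \cite[Lem.~3.2]{BFMS21}, there are homogeneous $G_m$-ergodic measures $\mu_i$ which induce $\nu_{P_i}$, and points $\Gamma g_i\in\supp\mu_i$ with $g_i\Hy^m=P_i$.

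A subsequence converges to the homogeneous measure on a closed orbit $\Gamma gS$, where $G_m\subseteq S$. As in the proof of that lemma, the unipotent elements of $S$ generate the group $\SO_0(U_Q)$ of a subspace $Q\supseteq\Hy^m$, and $S$ preserves $Q$. Thus $P=gQ$ belongs to $\cP$ and $\nu_{P_i}\to\nu_P$.

The set $\Gamma gS\subseteq G$ is a locally finite union of cosets of $S$, and $G_m$ is connected. So Theorem~\ref{thm:MS} gives $\gamma_i\in\Gamma$ with $\gamma_ig_iG_m\subseteq gSh_i$. Applying both sides to $o$, we see that $\gamma_iP_i$ stays within distance $d(o,h_io)$ of $P$. Hence $\partial(\gamma_iP_i)\subseteq\partial P$, and so $\gamma_iP_i\subseteq P$.
\end{proof}

\begin{lemma}\label{lem:moore}
Let $X$ be a complete connected hyperbolic manifold of dimension $m\ge2$. If $L^2(T^1X)$ contains a non-zero function invariant under the geodesic flow, then $X$ has finite volume.
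\end{lemma}

\begin{proof}
We may assume that $X=\Lambda\backslash\Hy^m$ is orientable. The function defines a vector in $L^2(\Lambda\backslash G_m)$ fixed by a closed non-compact subgroup. By the Howe--Moore theorem \cite{HM79} it is fixed by $G_m$, so it is a non-zero constant.
\end{proof}

\section{Virtual retractions}

The covers in Theorem~\ref{thm:main} come from the theory of special cube complexes. We recall the two results that we need. Quasiconvex subgroups of $\Gamma$ are the same as convex cocompact ones. They include cyclic subgroups and cocompact stabilisers of subspaces.

\begin{thm}[{\cite{BHW11,HW08,Min06}}]\label{thm:special}
After passing to a subgroup of finite index, $\Gamma$ is the fundamental group of a compact special cube complex. Every quasiconvex subgroup of $\Gamma$, and every product of two such subgroups, is then closed in the profinite topology.
\end{thm}

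We call such a group $\Gamma$ \emph{special}. This property passes to subgroups of finite index. The next statement is a case of a theorem of Shepherd, which builds on \cite{HW12}.

\begin{thm}[{\cite[Thm.~1.6]{She23}}]\label{thm:shepherd}
Let $\Gamma$ be special and let $J,K\le\Gamma$ be quasiconvex. Assume that $J$ meets every conjugate of $K$ trivially. Then there are a normal subgroup $\dot\Gamma\le\Gamma$ of finite index and a homomorphism $\rho\colon\dot\Gamma\to J$ such that
\begin{enumerate}[label=\roman*)]
\item $\rho$ is the identity on $J\cap\dot\Gamma$,
\item $\rho$ is trivial on $\gamma K\gamma^{-1}\cap\dot\Gamma$ for every $\gamma\in\Gamma$.
\end{enumerate}
\end{thm}

\begin{de}
The space of \emph{virtual classes} of $\Gamma$ is
\[
 \cH(\Gamma)=\varinjlim\Hom(\Gamma',\Q),
\]
where $\Gamma'$ runs through the subgroups of finite index. A virtual class \emph{vanishes} on a subgroup $K\le\Gamma$ if one, and hence every, representative $\Gamma'\to\Q$ vanishes on $K\cap\Gamma'$.
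\end{de}

The group $\Gamma$ acts on $\cH(\Gamma)$ by conjugation, with finite orbits. Taking $J$ cyclic in Theorem~\ref{thm:shepherd} gives the following.

\begin{cor}\label{cor:separate}
Let $\Gamma$ be special and $K\le\Gamma$ quasiconvex. Let $1\ne h\in\Gamma$ have no non-trivial power in a conjugate of $K$. Then some virtual class vanishes on all conjugates of $K$ but not on $\langle h\rangle$.
\end{cor}

We also use the following standard way of producing non-zero intersection numbers (cf.\ \cite{MR81,BHW11}).

\begin{lemma}\label{lem:intersection}
Let $\Gamma$ be special, and let $P\in\cP_j$ and $W\in\cP_{n-j}$ meet in exactly one point. There is $\Gamma'\le\Gamma$ of finite index such that $\Gamma'_P\backslash P$ and $\Gamma'_W\backslash W$ are orientable and $[P]\cdot[W]\ne0$ in $\Gamma'\backslash\Hy^n$.
\end{lemma}

\begin{proof}
Let $\Gamma_P^+$ and $\Gamma_W^+$ be the stabilisers of $P$ and $W$ as oriented subspaces. The set $S=\{\gamma\in\Gamma: P\cap\gamma W\ne\emptyset\}$ is a finite union of double cosets $\Gamma_P^+\gamma\Gamma_W^+$. Since $\Gamma_P^+\Gamma_W^+$ is profinitely closed, there is a normal subgroup $\Gamma'$ of finite index with $\Gamma'\cap S\subseteq\Gamma_P^+\Gamma_W^+$.

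The group $\Gamma_P\cap\Gamma_W$ fixes a point and is therefore trivial. As $\Gamma_P,\Gamma_W\subseteq S$, this gives $\Gamma'_P\subseteq\Gamma_P^+$ and $\Gamma'_W\subseteq\Gamma_W^+$. If $\gamma=ab$ with $a\in\Gamma_P^+$ and $b\in\Gamma_W^+$, then $a$ carries the oriented pair $(P,W)$ to $(P,\gamma W)$. So all intersections in $\Gamma'\backslash\Hy^n$ are transverse and have the same sign, and there is at least one.
\end{proof}

\section{Results on geodesic cycles}

\subsection{Periods along totally geodesic submanifolds}\label{ssec:periods}

The first step is to prove Theorem~\ref{thm:lefschetz}. Proposition~\ref{prop:gap} gives no spectral gap for $\Gamma_P\backslash P$ itself. The following concentration property, however, survives under covers of bounded degree.

\begin{lemma}\label{lem:concentration}
For $r\ge1$ and $L>0$ there is $R=R(r,L)$ with the following property. Let $\pi\colon N\to N_0$ be a Riemannian covering of degree $d$ between closed connected manifolds with $\lambda_1(N_0)\ge3/16$. Let $A\le\R^r$ be a discrete subgroup and $u\colon N\to\R^r/A$ a smooth map with $\|du\|\le L$. Then the preimage of some ball of radius $R$ has volume at least $\vol(N)/(2d)$.
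\end{lemma}

\begin{proof}
Fix a smooth real function $\psi$ supported in the unit ball of $\R^r$ with $\|\psi\|_2=1$. Put $R=4L\|\nabla\psi\|_2$ and $\psi_R(z)=R^{-r/2}\psi(z/R)$. Regard $u(y)$ as a coset in $\R^r$. For $t\in\R^r/A$ and $x\in N_0$, define
\[
 w_t(x)=\Bigl(\sum_{y\in\pi^{-1}(x)}\ \sum_{z\in u(y)}\psi_R(z-t)^2\Bigr)^{1/2}.
\]
Locally $w_t$ is the norm of a smooth vector-valued function. Hence it is Lipschitz, and almost everywhere
\[
 |\nabla w_t(x)|^2\le L^2\sum_{y\in\pi^{-1}(x)}\ \sum_{z\in u(y)}|\nabla\psi_R(z-t)|^2 .
\]
Unfolding the integral over $t$ yields
\begin{equation}\label{eq:unfold}
 \int_{\R^r/A}\|w_t\|_2^2\,dt=d\vol(N_0),\qquad
 \int_{\R^r/A}\|\nabla w_t\|_2^2\,dt\le\frac{d}{16}\vol(N_0).
\end{equation}
If $\{w_t>0\}$ has at most half the volume of $N_0$, then by the Cauchy--Schwarz inequality
\[
 \|\nabla w_t\|_2^2\ge\frac3{16}\Bigl(\|w_t\|_2^2-\frac{\|w_t\|_1^2}{\vol(N_0)}\Bigr)\ge\frac3{32}\|w_t\|_2^2 .
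\]
By \eqref{eq:unfold}, this cannot hold for all $t$. For some $t$, the preimage under $u$ of the ball of radius $R$ about $t$ therefore projects onto more than half of $N_0$. Its volume is at least $\vol(N_0)/2=\vol(N)/(2d)$.
\end{proof}

\begin{prop}\label{prop:key}
Let $\varphi\colon\Gamma\to\Z^r$ be a homomorphism. Let $P_i,P\in\cP$ satisfy $P_i\subseteq P$ and $\nu_{P_i}\to\nu_P$. Along a subsequence, the groups $\varphi(\Gamma_{P_i})$ are all equal and have the same rank as $\varphi(\Gamma_P)$.
\end{prop}

\begin{proof}
We may assume that $\varphi$ is onto and $r\ge1$. Put $A_i=\varphi(\Gamma_{P_i})$ and $A=\varphi(\Gamma_P)$. After passing to a subsequence, the indicator functions of the $A_i$ converge pointwise to that of a subgroup $A_\infty$. Since $A_\infty$ is finitely generated, we may assume that it is contained in every $A_i$. Together with Lemma~\ref{lem:nested}, this gives
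\begin{equation}\label{eq:sandwich}
 A_\infty\subseteq A_i\subseteq\Z^r\cap\Q A .
\end{equation}
It suffices to show that $A_\infty\cap A$ has finite index in $A$. Indeed, the outer groups in \eqref{eq:sandwich} then have the same rank, and only finitely many groups lie between them.

\emph{Step 1: Recentred lifts.} Put $\Gamma_i=\varphi^{-1}(A_i)$ for $1\le i\le\infty$. These subgroups are normal in $\Gamma$. Integrating closed one-forms on $M$ gives a smooth map $f\colon\Hy^n\to\R^r$ with $f(\gamma x)=f(x)+\varphi(\gamma)$ and $\|df\|\le L$ for some $L$. It induces maps $\Gamma_{P_i}\backslash P_i\to\R^r/A_i$.

The manifold $\Gamma_{P_i}\backslash P_i$ covers $(\Gamma_0)_{P_i}\backslash P_i$ with degree at most $d_0=[\Gamma_0:\Gamma]$. By Proposition~\ref{prop:gap} and Lemma~\ref{lem:concentration}, a proportion at least $1/(2d_0)$ of it is mapped within distance $R$ of a coset $t_i+A_i$, where $R$ is independent of $i$. Choose $\delta_i\in\Gamma$ with $|t_i+\varphi(\delta_i)|\le\sqrt r$, and set
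\[
 \eta_i=\sum_{\gamma\in\Gamma_i/\Gamma_{P_i}}(\delta_i\gamma)_*m_{P_i}.
\]
This measure is invariant under $\Gamma_i$ and under the geodesic flow. It has mass one modulo $\Gamma_i$, and $\eta_i\le\nu_{P_i}$ by \eqref{eq:nu}.

The map $f$ is proper on $\ker\varphi\backslash\Hy^n$. So there is a compact set $C\subset T^1\Hy^n$ whose $\ker\varphi$-translates cover all unit vectors based in $\{|f|\le R+\sqrt r\}$. By the choice of $\delta_i$,
\begin{equation}\label{eq:mass}
 \eta_i(C)\ge\frac1{2d_0}\qquad\text{for all } i.
\end{equation}

\emph{Step 2: The limit.} Since $\eta_i\le\nu_{P_i}\to\nu_P$, a subsequence of $(\eta_i)$ converges to a measure $\eta\le\nu_P$. It is invariant under $\Gamma_\infty$ and under the geodesic flow, and it is non-zero by \eqref{eq:mass}.

We claim that $\eta$ has mass at most one modulo $\Gamma_\infty$. Let $\phi\ge0$ be continuous and compactly supported, with $\sum_{\gamma\in\Gamma_\infty}\phi\circ\gamma\le1$. Only finitely many $\gamma\in\Gamma$ satisfy $\gamma\supp\phi\cap\supp\phi\ne\emptyset$. For large $i$, those among them which lie in $\Gamma_i$ lie in $\Gamma_\infty$. Thus a $\Gamma_i$-orbit meets $\supp\phi$ inside a single $\Gamma_\infty$-orbit, and $\sum_{\gamma\in\Gamma_i}\phi\circ\gamma\le1$. It follows that $\int\phi\,d\eta_i\le1$ for large $i$. Hence $\int\phi\,d\eta\le1$, which proves the claim.

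\emph{Step 3: Conclusion.} The measure $\eta$ gives positive mass to $T^1Q$ for some translate $Q$ of $P$. The other translates meet $T^1Q$ in null sets for the Liouville measures involved. So $\eta|_{T^1Q}$ has a density $0\le\theta\le1$ with respect to $m_Q$. Moreover, for $\Lambda=\Gamma_\infty\cap\Gamma_Q$, the map $\Lambda\backslash T^1Q\to\Gamma_\infty\backslash T^1\Hy^n$ is injective off a null set.

By Step 2, $\theta$ is a non-zero flow-invariant function on $\Lambda\backslash T^1Q$ which is integrable. Being bounded, it is square-integrable. Lemma~\ref{lem:moore} shows that $\Lambda$ has finite index in $\Gamma_Q$. As $\varphi(\Gamma_Q)=A$, the group $A_\infty\cap A$ has finite index in $A$.
\end{proof}

\begin{cor}\label{cor:finite}
Let $\varphi\colon\Gamma\to\Z^r$ be a homomorphism.
\begin{enumerate}[label=\alph*)]
\item The set $\{\varphi(\Gamma_P):P\in\cP\}$ is finite.
\item The set $\{P\in\cP:\varphi(\Gamma_P)=0\}$ has finitely many $\Gamma$-orbits of maximal elements.
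\item Outside finitely many $\Gamma$-orbits in $\cP_{n-1}$, the group $\varphi(\Gamma_P)$ has finite index in $\varphi(\Gamma)$.
\end{enumerate}
\end{cor}

\begin{proof}
In each case we apply Corollary~\ref{cor:MS} and Proposition~\ref{prop:key} to a sequence $(P_i)$ violating the assertion. In a), the groups $\varphi(\Gamma_{P_i})$ cannot be pairwise distinct. In b), take pairwise inequivalent maximal elements. Their limit $P$ satisfies $\varphi(\Gamma_P)=0$, so maximality gives $P_i=P$ for all $i$, a contradiction. In c), the limit of pairwise inequivalent hyperplanes is $\Hy^n$, so their images have the rank of $\varphi(\Gamma)$ along a subsequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lefschetz}]
Let $\Pi=\pi_1(M)$ and $\Gamma=\Pi\cap\Gamma_0$. Let $\varphi$ be the map from $\Pi$ to $H_1(M,\Z)$ modulo torsion. The group $\varphi(\Pi_P)$ lies between $\varphi(\Gamma_P)$ and its saturation, so it takes finitely many values by Corollary~\ref{cor:finite}~a). A finitely generated abelian group has only finitely many subgroups with a given image modulo torsion. This proves the first assertion. The second follows from the first and Corollary~\ref{cor:finite}~c).
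\end{proof}

We draw two consequences. The first concerns cycles in cyclic covers.

\begin{lemma}\label{lem:invariant}
Let $\alpha\colon\Gamma\to\Z$ be onto, and let $M_\ell\to M$ be the cover defined by $\alpha\bmod\ell$. There is $\ell_0$ such that, for all primes $\ell>\ell_0$ and all $P\in\cP$ with $\alpha(\Gamma_P)\ne0$, the class $[P]\in H_*(M_\ell,\Q)$, if defined, is invariant under the deck group.
\end{lemma}

\begin{proof}
By Corollary~\ref{cor:finite}~a), the non-zero groups $\alpha(\Gamma_P)$ have index at most some $\ell_0\ge2$ in $\Z$. For a prime $\ell>\ell_0$, the group $\Gamma_P$ therefore maps onto the deck group $\Z/\ell$. So the deck group preserves $[P]$ up to sign. The sign is trivial because $\ell$ is odd.
\end{proof}

The second consequence allows us to replace a family of virtual classes by a single one. For a subset $\cE\subseteq\cH(\Gamma)$, let $\cP(\cE)$ be the set of $P\in\cP$ such that every element of $\cE$ vanishes on $\Gamma_P$.

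\begin{prop}\label{prop:single}
Let $\cV\subseteq\cH(\Gamma)$ be a non-zero $\Gamma$-stable subspace. Then there is $0\ne\alpha\in\cV$ with $\cP(\{\alpha\})=\cP(\cV)$.
\end{prop}

\begin{proof}
Let $\cE\subseteq\cV$ be a non-zero finite-dimensional $\Gamma$-stable subspace. It consists of the rational linear forms composed with some epimorphism $\varphi\colon\Gamma'\to\Z^r$, where $\Gamma'$ has finite index in $\Gamma$.

Suppose that $\cP(\cE)\setminus\cP(\cV)$ is non-empty, and let $m$ be the largest dimension of its elements. Any element $P$ of dimension $m$ is maximal in $\cP(\cE)$. Indeed, a strictly larger $Q\in\cP(\cE)$ would lie in $\cP(\cV)$, and then so would $P$ by Lemma~\ref{lem:nested}. By Corollary~\ref{cor:finite}~b), these elements $P$ form finitely many $\Gamma$-orbits.

For each orbit representative $P$, adjoin to $\cE$ a class in $\cV$ which does not vanish on $\Gamma_P$, together with its conjugates. This removes all elements of dimension $m$ from $\cP(\cE)\setminus\cP(\cV)$ and adds none. After at most $n$ such steps we have $\cP(\cE)=\cP(\cV)$.

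For this final $\cE$ and its map $\varphi$, there are only finitely many non-zero groups $\varphi(\Gamma'_P)$ by Corollary~\ref{cor:finite}~a). Let $\alpha$ be the composite of $\varphi$ with a non-zero linear form which vanishes on none of them.
\end{proof}

\subsection{The case $j>n/2$}

In this subsection we prove the following theorem, which implies Theorem~\ref{thm:main} for $j>n/2$.

\begin{thm}\label{thm:high}
Let $n/2<j\le n-1$. There are a finite cover $M_1$ of $M$ and an epimorphism $\alpha\colon\pi_1(M_1)\to\Z$ such that, for all large primes $\ell$,
\[
 b_j(M_\ell)\ge\ell\qquad\text{and}\qquad\dim Z_j(M_\ell)\le b_j(M_1).
\]
\end{thm}

We may assume that $\Gamma$ is special. The cycles which make $b_j$ large are obtained by cutting and regluing totally geodesic manifolds. Constructions of this kind are well known (see \cite{BC08}, and compare \cite{HJ26} for non-geodesic hypersurfaces in the present manifolds). We write $\partial K$ for the limit set of a subgroup $K\le\Gamma$.

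\begin{lemma}\label{lem:bend}
There are a quasiconvex subgroup $K\le\Gamma$, a finite cover $M'$ of $M$, and maps $B\to M'$ and $B^*\to M'$ from closed connected oriented manifolds of dimensions $j$ and $n-j$, such that
\begin{enumerate}[label=\alph*)]
\item $[B]\cdot[B^*]\ne0$,
\item the images of $\pi_1(B)$ and $\pi_1(B^*)$ each have a subgroup of finite index contained in a $\Gamma$-conjugate of $K$,
\item $\partial K$ is homeomorphic to $S^{j-1}$ and is not contained in a round sphere of dimension $j-1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The subspaces.} As $1\le n-j\le j-1$, we can choose rational subspaces $W_0\subseteq D$ of dimensions $n-j$ and $j-1$. The spaces $U_{W_0}$ and $U_D$ have complementary dimensions in $V_\R$. Since $\Gamma$ is Zariski dense in $\SO(V)$, some $\Gamma$-translate $W$ of $W_0$ satisfies $U_W\cap U_D=0$.

Let $P_1$ be the subspace spanned by $D$ and a rational point of $W$. It is rational of dimension $j$ and meets $W$ in exactly one point. Let $P_2$ be the subspace whose linear span is generated by $U_D$ and a non-zero rational vector of $U_{P_1}^\perp$. Then $P_1$ and $P_2$ meet at a right angle along $D$. Apply Lemma~\ref{lem:intersection} to $P_1$ and $W$ to obtain $\Gamma'$. Put $M'=\Gamma'\backslash\Hy^n$ and $B^*=\Gamma'_W\backslash W$.

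\emph{The gluing.} By the local-to-global principle for quasi-geodesics, there is $T>0$ with the following property. A broken geodesic in $\Hy^n$ is a quasi-geodesic, with uniform constants, if its angles are at least $\pi/2$ and all its segments except the first and the last are longer than $T$.

Let $\Theta$ be the pointwise stabiliser of $U_D^\perp$ in $\Gamma'$. The elements $\gamma\in\Gamma'$ with $d(D,\gamma D)\le T$ form finitely many double cosets of $\Theta$. By Theorem~\ref{thm:special}, there is a subgroup $\Gamma''$ of finite index in $\Gamma'$ which contains $\Theta$ and satisfies $d(D,\gamma D)>T$ for all $\gamma\in\Gamma''\setminus\Theta$.

For $i=1,2$, let $\Lambda_i\supseteq\Theta$ be the pointwise stabiliser of $U_{P_i}^\perp$ in $\Gamma''$. Then $N_i=\Lambda_i\backslash P_i$ is a closed orientable manifold. It contains $\Sigma=\Theta\backslash D$ as an embedded two-sided hypersurface whose distinct lifts to $P_i$ are more than $T$ apart.

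Orient $N_1$ and $N_2$ and cut both along $\Sigma$. The boundary of each cut manifold consists of two copies of $\Sigma$ with opposite orientations. Using the identity of $\Sigma$, glue each boundary component coming from $N_1$ to the oppositely oriented one coming from $N_2$. The result is a closed oriented hyperbolic $j$-manifold, possibly disconnected, with a map to $M'$ representing $[N_1]+[N_2]$.

We have $[N_1]\cdot[B^*]\ne0$. Hence $([N_1]+[N_2])\cdot[B^*]\ne0$ for at least one of the two orientations of $N_2$. Fix such an orientation, and let $B$ be a component of the glued manifold satisfying a). Let $K$ be the image of $\pi_1(B)$. It contains a conjugate of $\Theta$. By Lemma~\ref{lem:nested}, $\Theta$ contains a subgroup of finite index of $\Gamma_{W_0}$, which is conjugate to $\Gamma_W$. This proves b).

\emph{The limit set.} Lift $B\to M'$ to a map $b\colon\Hy^j\to\Hy^n$. The lifts of the gluing locus are disjoint walls, more than $T$ apart, which cut $\Hy^j$ into convex pieces. The map $b$ embeds each piece isometrically and bends by a right angle along each wall. It therefore sends geodesic segments to broken geodesics of the kind described above. So $b$ is a quasi-isometric embedding. Hence $K$ is quasiconvex and $\partial K$ is homeomorphic to $S^{j-1}$.

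Suppose that $\partial K\subseteq\partial Q$ for a subspace $Q$ of dimension $j$. Then $Q$ contains the image of every wall. Each piece lies within bounded distance of its boundary, so it has at least two walls. Two distinct walls span a subspace of dimension $j$. Thus $Q$ contains the image of every piece, which contradicts the bending.
\end{proof}

\begin{lemma}\label{lem:element}
For every $P\in\cP_j$ there is $1\ne h\in\Gamma_P$ which has no non-trivial power in a $\Gamma$-conjugate of $K$.
\end{lemma}

\begin{proof}
Suppose not. Consider the pairs of distinct points of $\partial\Hy^n$ which lie in a common $\Gamma$-translate of $\partial K$. They form a closed subset of the space of pairs of distinct points, because the convex hulls of these translates form a locally finite family. This subset contains the fixed point pairs of all non-trivial elements of $\Gamma_P$, and those are dense in $\partial P\times\partial P$. So $\partial P$ is covered by countably many translates of $\partial K$.

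By Baire's theorem, and after translating $P$, the set $\partial K$ contains a non-empty open subset $O$ of $\partial P$. By invariance of domain, $O$ is also open in $\partial K$. Choose $\kappa\in K$ whose attracting fixed point lies in $O$. Then $O\cap\kappa O$ is a non-empty open subset of $\partial P$ contained in $\kappa\,\partial P$. Two round spheres of dimension $j-1\ge1$ which share an open subset coincide, so $\kappa\,\partial P=\partial P$.

Every point of $\partial K$ other than the repelling fixed point of $\kappa$ is moved into $O$ by a power of $\kappa$, and hence lies in $\partial P$. Taking closures gives $\partial K\subseteq\partial P$, contrary to Lemma~\ref{lem:bend}~c).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:high}]
Let $\cV\subseteq\cH(\Gamma)$ be the $\Gamma$-stable space of virtual classes which vanish on all conjugates of $K$. By Lemma~\ref{lem:element} and Corollary~\ref{cor:separate}, no element of $\cP_j$ lies in $\cP(\cV)$. Proposition~\ref{prop:single} yields a class $\alpha\in\cV$ which vanishes on $\Gamma_P$ for no $P\in\cP_j$. After rescaling, it is represented by an epimorphism $\pi_1(M_1)\to\Z$, where $M_1$ is a finite cover of $M'$.

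For large primes $\ell$, Lemma~\ref{lem:invariant} shows that $Z_j(M_\ell)$ consists of classes invariant under the deck group. The space of invariant classes is isomorphic to $H_j(M_1,\Q)$. This proves the second inequality.

For the first, pull $B$ and $B^*$ back to $M_1$. This multiplies their intersection number by the degree of the cover. So there are components $B_1$ and $B_1^*$ of the pullbacks with $[B_1]\cdot[B_1^*]\ne0$. By Lemma~\ref{lem:bend}~b), $\alpha$ vanishes on their fundamental groups. They therefore lift to compact cycles $\hat B$ and $\hat B^*$ in the infinite cyclic cover of $M_1$. Let $\tau$ generate its deck group, and put
\[
 p(t)=\sum_{a\in\Z}\bigl(\hat B\cdot\tau^a\hat B^*\bigr)\,t^a\in\Z[t,t^{-1}].
\]
Then $p(1)=[B_1]\cdot[B_1^*]\ne0$.

In $M_\ell$, the intersection matrix of the $\ell$ lifts of $B_1$ with the $\ell$ lifts of $B_1^*$ is circulant. Its eigenvalues are the numbers $p(\zeta)$ with $\zeta^\ell=1$. The non-zero polynomial $p$ has finitely many roots, so none of these eigenvalues vanishes once the prime $\ell$ is large. The lifts of $B_1$ are then linearly independent, and $b_j(M_\ell)\ge\ell$.
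\end{proof}

\subsection{The case $j\le n/2$}

In the remaining range the dual cycle $B^*$ has dimension at least $j$ and itself contains totally geodesic $j$-manifolds. We use instead the middle homology of a submanifold of dimension $2j$.

By \cite[Cor.~1.4]{ABB17}, along any sequence of closed orientable hyperbolic $2j$-manifolds $Y$ whose injectivity radius tends to infinity, $b_j(Y)/\vol(Y)$ tends to a positive constant depending only on $j$. The injectivity radius does not decrease under covers, and the volume tends to infinity with it. Hence there is $R_j$ such that
\begin{equation}\label{eq:middle}
 b_j(Y')\ge\deg(Y'\to Y)
\end{equation}
for every connected finite cover $Y'$ of any such manifold $Y$ with injectivity radius at least $R_j$.

\begin{thm}\label{thm:low}
Theorem~\ref{thm:main} holds for $2\le j\le n/2$.
\end{thm}

\begin{proof}
Assume that $\Gamma$ is special and let $Q$ be a rational subspace of dimension $2j$. Apply Theorem~\ref{thm:shepherd} with $J=\Gamma_Q$ and $K=1$ to obtain $\rho\colon\dot\Gamma\to\Gamma_Q$. If $2j=n$, we take $\rho$ to be the identity. By residual finiteness, there is $\Delta\le\Gamma_Q\cap\dot\Gamma$ of finite index such that $\Delta\backslash Q$ is orientable and has injectivity radius at least $R_j$. After replacing $\Gamma$ by $\rho^{-1}(\Delta)$, the map $\rho\colon\Gamma\to\Delta$ is a retraction.

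The space $\cV=\rho^*\cH(\Delta)$ is $\Gamma$-stable. By Corollary~\ref{cor:separate} with $K=1$, every non-trivial element of $\Delta$ is detected by a virtual class of $\Gamma$, and hence by one of $\Delta$. Therefore
\[
 \cP(\cV)=\{P\in\cP:\rho(\Gamma_P)=1\}.
\]
Let $\alpha\in\cV$ be given by Proposition~\ref{prop:single}. After rescaling, $\alpha=\beta\circ\rho$ for an epimorphism $\beta\colon\Delta_1\to\Z$, where $\Delta_1\le\Delta$ has finite index. Put $M_1=\rho^{-1}(\Delta_1)\backslash\Hy^n$ and $Y_1=\Delta_1\backslash Q$. Let $M_\ell$ and $Y_\ell$ be the cyclic covers defined by $\alpha$ and $\beta$.

The map $\rho$ restricts to a retraction $\pi_1(M_\ell)\to\pi_1(Y_\ell)$. Both manifolds are aspherical, so it induces a surjection
\[
 \rho_*\colon H_j(M_\ell,\Q)\to H_j(Y_\ell,\Q).
\]
Let $\ell$ be a large prime and let $[P]$ be one of the generators of $Z_j(M_\ell)$. If $\alpha$ vanishes on $\Gamma_P$, then $\rho(\Gamma_P)=1$ and so $\rho_*[P]=0$. Otherwise $[P]$ is invariant under the deck group by Lemma~\ref{lem:invariant}. Thus $\rho_*Z_j(M_\ell)$ lies in the image of the invariant classes, and
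\[
 \dim\rho_*Z_j(M_\ell)\le b_j(M_1).
\]
Together with \eqref{eq:middle}, this gives
\[
 \dim\bigl(H_j(M_\ell,\Q)/Z_j(M_\ell)\bigr)\ge b_j(Y_\ell)-b_j(M_1)\ge\ell-b_j(M_1),
\]
which is a). If $2j=n$, then $\rho_*$ is the identity and b) follows as well.
\end{proof}

This completes the proof of Theorem~\ref{thm:main}.

\begin{cor}\label{cor:all}
Every closed arithmetic hyperbolic manifold of simplest type and dimension $n\ge3$ has a finite cover $M'$ such that $Z_j(M'')\ne H_j(M'',\Q)$ for all finite covers $M''$ of $M'$ and all $2\le j\le n-1$.
\end{cor}

\begin{proof}
A finite covering is surjective on rational homology and maps geodesic cycles to geodesic cycles. So failure of generation in degree $j$ passes to all finite covers. For each $j$, choose a cover $M_\ell$ from Theorem~\ref{thm:main} with $\ell>b_j(M_1)$, and let $M'$ be a common finite cover of these.
\end{proof}

\begin{rem}
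Part b) of Theorem~\ref{thm:main} is proved only for $j\ge n/2$. For smaller $j$, the subspaces $P$ with $\rho(\Gamma_P)=1$ may contribute to $Z_j(M_\ell)$ a subspace of unbounded dimension, and we do not know whether this can be avoided.
\end{rem}

\end{document}
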